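\documentclass{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{question}[theorem]{Question}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Aut}{Aut}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\normal}[1]{\langle\!\langle #1 \rangle\!\rangle}

\begin{document}

\title{Lifting generators in one-relator groups with torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a free group of finite rank $d$ and let $G=F/\normal{r^n}$, where $n\geqslant 2$ and $r\neq 1$ is neither primitive nor a proper power. We prove that every generating $d$-tuple of $G$ lifts to a basis of $F$. It follows that every automorphism of $G$ is induced by an automorphism of $F$, and that Magnus' isomorphism conjecture holds for all one-relator groups with torsion: two such groups are isomorphic precisely when an isomorphism of free groups takes one relator to the other or to its inverse. The case $d=2$ was proved by Pride in 1977.
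\end{abstract}

\maketitle

\section{Introduction}

If $F$ is a free group of finite rank $d$ and $G=F/N$, then each basis of $F$ projects to a generating $d$-tuple of $G$. A basic question about the presentation is whether the converse holds: does every generating $d$-tuple of $G$ lift to a basis of $F$? Generating $d$-tuples correspond to epimorphisms $F\to G$, and two of them are \emph{Nielsen equivalent} if the epimorphisms differ by an automorphism of $F$. The question is thus whether there is only one Nielsen class.

For torsion-free one-relator groups the answer is often negative. Brunner \cite{Br76} even found a group with infinitely many Nielsen inequivalent one-relator presentations. Pride \cite{Pr77} showed that, on two generators, groups with torsion behave very differently. Recall that an element of $F$ is \emph{primitive} if it belongs to a basis.

\begin{theorem}[Pride]
\label{pride}
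Let $F$ be free of rank two, let $1\neq r\in F$ be neither primitive nor a proper power and let $n\geqslant 2$. Then $F/\normal{r^n}$ has a single Nielsen class of generating pairs.
\end{theorem}

Pride's proof rests on an analysis of pairs of elements in HNN-extensions and is particular to two generators. Our main result removes the restriction on the rank.

\begin{theorem}
\label{main}
Let $F$ be free of finite rank $d$, let $1\neq r\in F$ be neither primitive nor a proper power and let $n\geqslant 2$. Then every generating $d$-tuple of $G=F/\normal{r^n}$ lifts to a basis of $F$.
\end{theorem}

The group $G$ maps onto $(\Z/n\Z)^d$, so these are exactly the generating tuples of least size. The conclusion can fail if $n=1$ or if $r$ is primitive, see Section \ref{sec:examples}.

An automorphism of $F/N$ is \emph{tame} if it is induced by an automorphism of $F$. The problem list \cite{BMS02} asks which one-relator groups have a single Nielsen class and which have only tame automorphisms. If $r$ is primitive, then $G\cong \Z/n\Z*F_{d-1}$ and Grushko's theorem answers both questions. Theorem \ref{main} and the following corollary answer them for all other one-relator groups with torsion.

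\begin{corollary}
\label{tame}
Under the hypotheses of Theorem \ref{main}, every automorphism of $G$ is induced by an automorphism of $F$ that sends $r$ to a conjugate of $r^{\pm1}$.
\end{corollary}

\subsection{Magnus' conjecture and the isomorphism problem}

Magnus conjectured that $F/\normal{u}$ and $F/\normal{v}$ can only be isomorphic if some automorphism of $F$ sends $v$ to $u^{\pm1}$, see \cite[Section 6.1]{MKS66}. Counterexamples were found by Zieschang \cite{Zi70} and by McCool--Pietrowski \cite{MP71}. These are torsion-free, which leaves the following problem.

\begin{problem}[Magnus' conjecture with torsion]
\label{magnus_problem}
Does a one-relator group with torsion determine its relator, up to inversion and automorphisms of the free group?
\end{problem}

Theorem \ref{pride} gives a positive answer for two generators. With more generators, Rosenberger \cite{Ro76} treated certain relators of surface type, and Kapovich--Schupp \cite{KS05} proved Magnus' conjecture for generic relators. One-relator groups with torsion are hyperbolic, so their isomorphism problem is decidable by the work of Dahmani--Guirardel \cite{DG11}, but that algorithm does not describe the isomorphism classes. We refer to Linton--Nyberg-Brodda \cite{LNB25} for the history of the subject. To our knowledge, Problem \ref{magnus_problem} has remained open in every rank $d\geqslant 3$. We solve it in full.

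\begin{theorem}
\label{magnus}
Let $F$ and $F'$ be free groups of finite rank, let $u\in F$ and $v\in F'$, and suppose that $F/\normal{u}$ has torsion. The following are equivalent:
\begin{enumerate}
\item $F'/\normal{v}\cong F/\normal{u}$.
\item There is an isomorphism $F'\to F$ sending $v$ to $u^{\pm1}$.
\end{enumerate}
In particular, Whitehead's algorithm solves the isomorphism problem for one-relator groups with torsion.
\end{theorem}

Our starting point is Linton's solution of the relation lifting problem for right orderable groups with cyclic relation module \cite{Lin24}. It combines two facts. Over a right orderable group, multiplying an element of the group ring by a non-scalar never keeps it within its own support: there are no \emph{engulfing} elements. And, by a theorem of Weinbaum, a relator traces out an embedded cycle in the Cayley graph. Together these allow one to pass from a statement about chains to a statement about words. We use this idea to lift generators rather than relations. The group $G$ is not orderable, so we work over its quotient $Q=F/\normal{r}$, which is. We obtain the following criterion, a special case of Theorem \ref{criterion}.

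\begin{theorem}
\label{criterion_intro}
Let $r$ be as in Theorem \ref{main} and cyclically reduced. Let $\Delta$ be a connected graph of rank $d+1$, labelled by the generators of $F$, such that $\pi_1(\Delta)\to Q$ is surjective. Let $A$ and $B$ be closed paths at the same vertex, both spelling $r$. If $AB$ is primitive in $\pi_1(\Delta)$, then so is $AB^{-1}$.
\end{theorem}

To prove Theorem \ref{main}, we lift the given tuple to $F$ and add as few conjugates of $r^n$ as are needed to generate $F$. We represent these data by a $2$-complex and fold it until two $2$-cells, or two parts of one $2$-cell, first meet at the same position of $r$. At that moment we collapse the complex and find a better lift. The collapses are supplied by an inequality of Louder--Wilton \cite{LW22}. When $n\geqslant 3$ this inequality suffices. When $n=2$ it may leave one $2$-cell standing, and Theorem \ref{criterion_intro} is what removes it. The use of Stallings folds together with moves across relators to study Nielsen classes goes back to Arzhantseva--Ol'shanskii \cite{AO96} and Kapovich--Schupp \cite{KS05}.

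\section{Preliminaries}

\subsection{One-relator groups}

We collect the classical results that we need.

\begin{theorem}
\label{classical}
Let $F$ be free of finite rank $d$, let $u,v\in F$ and let $1\neq r\in F$ be cyclically reduced and not a proper power.
\begin{enumerate}
\item If $\normal{u}=\normal{v}$, then $v$ is conjugate to $u^{\pm1}$.
\item If $F/\normal{u}$ is generated by fewer than $d$ elements, then $u$ is primitive.
\item In $F/\normal{r^n}$, where $n\geqslant1$, the element $r$ has order $n$ and every element of finite order is conjugate to a power of $r$.
\item No proper non-empty subword of $r$ is trivial in $F/\normal{r}$.
\item The group $F/\normal{r}$ is right orderable.
\end{enumerate}
\end{theorem}

The first two statements are due to Magnus and Whitehead, see \cite[Propositions II.5.8, II.5.10 and II.5.11]{LS77}. The third is due to Karrass--Magnus--Solitar, see \cite[Theorem IV.5.2]{LS77}, and the fourth to Weinbaum \cite{We72}. For the fifth, $F/\normal{r}$ is locally indicable by Brodski\u{\i} \cite{Br84} and Howie \cite{Ho82}, and hence right orderable by Burns--Hale \cite{BH72}. We also use the Hopf property: an epimorphism from a free group of rank $d$ to a free group of rank at least $d$ is an isomorphism.

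From now until the end of Section \ref{sec:lifting}, we fix a basis $x_1,\ldots,x_d$ of $F$, an integer $n\geqslant 2$ and a cyclically reduced word $r\neq1$ that is neither primitive nor a proper power. We write
\[
G=F/\normal{r^n},\qquad Q=F/\normal{r},
\]
and denote the quotient map by $\pi\colon F\to G$. By Theorem \ref{classical}(2), the group $Q$ cannot be generated by fewer than $d$ elements.

\subsection{Group rings and engulfing}

Let $\FF_2$ be the field with two elements. The next lemma is the absence of engulfing elements from \cite[Section 2]{Lin24}. Its last assertion is the classical triviality of units.

\begin{lemma}
\label{engulfing}
Let $\mu,\nu\in\FF_2Q$ be non-zero. If $\supp(\mu\nu)\subset\supp(\nu)$, then $\mu=1$. In particular, if $\mu\nu=1$, then $|\supp(\mu)|=1$.
\end{lemma}

\begin{proof}
Fix a right-invariant order on $Q$ and let $a$ and $b$ be the greatest elements of $\supp(\mu)$ and $\supp(\nu)$. In any expression of the greatest element $c$ of $\supp(\mu)\supp(\nu)$ as a product, the first factor is $a$. So the expression is unique and $c\in\supp(\mu\nu)\subset\supp(\nu)$. Thus $ab\leqslant c\leqslant b$, which gives $a\leqslant 1$. Symmetrically, the least element of $\supp(\mu)$ is at least $1$, so $\mu=1$. If $\mu\nu=1$, apply this to $g\mu$ and $\nu$, where $g\in\supp(\nu)$.
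\end{proof}

\subsection{Labelled graphs and folds}

A \emph{labelled graph} is a finite connected graph $\Gamma$ in which each edge $e$ is oriented, from $\iota e$ to $\tau e$, and is labelled by one of $x_1,\ldots,x_d$. Maps of labelled graphs preserve orientations and labels. We write $V\Gamma$ and $E\Gamma$ for the sets of vertices and edges, and $\rk\Gamma=|E\Gamma|-|V\Gamma|+1$. Each path spells a word, so there is a homomorphism $\pi_1(\Gamma)\to F$. A change of basepoint alters it by a conjugation.

Call $\Gamma$ \emph{full} if $\pi_1(\Gamma)\to Q$ is surjective. A full graph has rank at least $d$, and a labelled graph that receives a map from a full graph is full.

We will often use the following observation. If a closed path $\gamma$ crosses an edge $e$ exactly once, then $\Gamma-e$ is connected and
\begin{equation}
\label{once}
\pi_1(\Gamma)=\pi_1(\Gamma-e)*\langle\gamma\rangle,
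\end{equation}
where $\gamma$ is joined to the basepoint by any path in $\Gamma-e$. In particular, $\gamma$ is primitive.

A \emph{fold} identifies two distinct edges that have the same label and either the same initial vertex or the same terminal vertex. If the edges share both their initial and their terminal vertex, then the fold lowers the rank by one. Otherwise it is a homotopy equivalence. If $\pi_1(\Gamma)\to F$ is surjective, then a sequence of folds takes $\Gamma$ to the rose with $d$ petals. Each finitely generated subgroup $L\leqslant F$ is the fundamental group of a based labelled graph $\Gamma_L$ that admits no folds. If $L$ contains a conjugate of $r$, then some closed path in $\Gamma_L$ spells $r$. See Stallings \cite{St83} for these facts.

Let $S$ be the labelled cycle that spells $r$, starting from a base vertex. Define $g\colon VS\to Q$ by sending each vertex to the prefix of $r$ that leads to it. By Theorem \ref{classical}(4), the map $g$ is injective. If $s\in ES$ has label $x$, then
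\begin{equation}
\label{step}
g(\tau s)=g(\iota s)x.
\end{equation}
Since $r$ is cyclically reduced, distinct edges of $S$ with the same label have distinct initial vertices and distinct terminal vertices.

\subsection{Chains and unimodular elements}

For a labelled graph $\Gamma$, let $C_1(\Gamma)$ be the free left $\FF_2Q$-module on $E\Gamma$. Write $\overline{\gamma}\in Q$ for the element spelled by a path $\gamma$. The chain $[\gamma]\in C_1(\Gamma)$ is defined by
\[
[e]=e,\qquad [e^{-1}]=\overline{e}^{\,-1}e,\qquad [\gamma\gamma']=[\gamma]+\overline{\gamma}[\gamma'].
\]
It depends only on the homotopy class of $\gamma$ relative to its endpoints.

A \emph{derivation} is a map $D\colon\pi_1(\Gamma)\to\FF_2Q$ with $D(\gamma\gamma')=D(\gamma)+\overline{\gamma}D(\gamma')$. Say that $\gamma\in\pi_1(\Gamma)$ is \emph{unimodular} if $D(\gamma)=1$ for some derivation $D$. Derivations can be prescribed arbitrarily on a basis, so primitive elements are unimodular.

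\begin{lemma}
\label{unimodular}
If $\gamma\in\pi_1(\Gamma)$ is unimodular, then there is a module homomorphism $\psi\colon C_1(\Gamma)\to\FF_2Q$ with $\psi([\gamma])=1$.
\end{lemma}

\begin{proof}
Let $D$ be a derivation with $D(\gamma)=1$. Choose a spanning tree $T$ and let $\{\gamma_e\}_{e\notin T}$ be the associated basis of $\pi_1(\Gamma)$. Then $[\gamma_e]$ is the sum of $q_ee$, for some $q_e\in Q$, and a combination of edges of $T$. Set $\psi(e)=q_e^{-1}D(\gamma_e)$ for $e\notin T$ and $\psi(e)=0$ for $e\in T$. The derivations $D$ and $\psi([\,\cdot\,])$ agree on a basis, so they are equal.
\end{proof}

\section{Orders and free edges}

In this section we introduce the complexes that we will fold, and show that those of small rank can be collapsed.

\begin{definition}
An \emph{$r$-complex} $Y$ consists of a labelled graph $\Gamma$, a finite and possibly empty disjoint union of labelled cycles $P$, a map $\lambda\colon P\to\Gamma$ and a covering map $\sigma\colon P\to S$, both preserving orientations and labels. We regard $Y$ as the $2$-complex obtained from $\Gamma$ by attaching a \emph{cell} along each component of $P$. The \emph{degree} of a cell is the degree of $\sigma$ on its component, and $\deg Y$ is the sum of the degrees of the cells.

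We say that $Y$ is \emph{edge-separated} if $(\lambda,\sigma)\colon EP\to E\Gamma\times ES$ is injective, and \emph{vertex-separated} if $(\lambda,\sigma)\colon VP\to V\Gamma\times VS$ is injective. We say that $Y$ is \emph{full} if $\Gamma$ is.
\end{definition}

The boundary of a cell of degree $m$ spells $r^m$. Folding $Y$ means folding $\Gamma$ and composing $\lambda$ with the fold; $P$ and $\sigma$ are left unchanged.

\begin{lemma}
\label{one_fold}
If $Y$ is vertex-separated and $Y'$ is obtained from $Y$ by one fold, then $Y'$ is edge-separated.
\end{lemma}

\begin{proof}
Suppose that the folded edges share their initial vertex, the other case being symmetric. Let $p,p'\in EP$ have the same image in $S$ and in the graph of $Y'$. In $\Gamma$, the edges $\lambda(p)$ and $\lambda(p')$ are either equal or the folded pair, so $\lambda(\iota p)=\lambda(\iota p')$. Also $\sigma(\iota p)=\sigma(\iota p')$. Hence $\iota p=\iota p'$, and $p=p'$ since $\sigma$ is a covering.
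\end{proof}

An edge of $\Gamma$ is \emph{free} if it has exactly one preimage in $P$. A \emph{collapse} deletes a free edge, keeping its endpoints, together with the cell that crosses it. This is a homotopy equivalence of $2$-complexes and lowers $\rk\Gamma$ by one. It preserves the properties of being full and of being edge-separated.

The following is a form of the dependence theorem of Louder--Wilton \cite{LW22}. We include a proof of the version we need. The argument is theirs, with the right order on $Q$ playing the role of their stacking.

\begin{theorem}[Louder--Wilton]
\label{inequality}
If $Y$ is a full, edge-separated $r$-complex without free edges, then
\[
\rk\Gamma\geqslant d+\deg Y-1.
\]
\end{theorem}

\begin{proof}
Put $\delta=\deg Y$. As $\rk\Gamma\geqslant d$, we may assume that $\delta\geqslant2$. Let $\mathcal{V}$ be the bipartite graph with vertex set $V\Gamma\sqcup VS$ and with an edge joining $\lambda(p)$ to $\sigma(p)$ for each $p\in VP$. Define $\mathcal{E}$ in the same way from $E\Gamma\sqcup ES$ and $EP$. The components of $\mathcal{V}$ and of $\mathcal{E}$ are the vertices and edges of the pushout $\widehat{\Gamma}$ of $\lambda$ and $\sigma$. This is a labelled graph that receives a map from $\Gamma$, so $\rk\widehat{\Gamma}\geqslant d$.

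Choose a right-invariant order on $Q$ and pull it back along $g$ to a total order on $VS$. For $s,s'\in ES$ with the same label, declare $s<s'$ if $\iota s<\iota s'$. By \eqref{step}, this is equivalent to $\tau s<\tau s'$. All vertices in a component of $\mathcal{E}$ have the same label, so the elements of $ES$ in each component are totally ordered.

For $t\in VS$, let $\mathcal{V}_{<t}$ be the subgraph of $\mathcal{V}$ spanned by $V\Gamma$ and the elements of $VS$ less than $t$. Let $\kappa(t)$ be the number of components of $\mathcal{V}_{<t}$ that contain a neighbour of $t$. Define $\mathcal{E}_{<s}$ and $\kappa(s)$ likewise for $s\in ES$. Build $\mathcal{V}$ from $V\Gamma$ by adding the elements of $VS$ in increasing order. Adding $t$ lowers the number of components by $\kappa(t)-1$. The same holds for $\mathcal{E}$, one label at a time. Since $|VS|=|ES|$, we obtain
\begin{equation}
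\label{count}
\rk\Gamma-\rk\widehat{\Gamma}=\sum_{s\in ES}\kappa(s)-\sum_{t\in VS}\kappa(t).
\end{equation}
The map $\iota$ sends $\mathcal{E}_{<s}$ into $\mathcal{V}_{<\iota s}$. Because $\sigma$ is a covering, it sends the neighbours of $s$ onto the neighbours of $\iota s$. Hence $\kappa(\iota s)\leqslant\kappa(s)$, and similarly $\kappa(\tau s)\leqslant\kappa(s)$.

Let $\mathcal{C}$ be a component of $\mathcal{E}$ that meets $ES$. It is a simple graph, as $Y$ is edge-separated. It has no vertex of valence one, as $\delta\geqslant2$ and there are no free edges. Choose a block $\mathcal{B}$ of $\mathcal{C}$ containing at most one cut vertex of $\mathcal{C}$. It is not a single edge, so it is $2$-connected and contains at least two elements of $ES$. One of the greatest and the least of these is not a cut vertex of $\mathcal{C}$. The choice of $\mathcal{B}$ did not involve the order, so after reversing the order on $Q$ if necessary, we may assume that it is the greatest, $s_1$. All neighbours of $s_1$ then lie in $\mathcal{B}-s_1$, which is a connected subgraph of $\mathcal{E}_{<s_1}$. Thus $\kappa(s_1)=1$, and so $\kappa(t_1)=1$ for $t_1=\iota s_1$.

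Let $s_0$ be the least edge of $S$ with some given label. Then $\mathcal{E}_{<s_0}$ has no edges and $s_0$ has $\delta$ distinct neighbours, so $\kappa(s_0)=\delta$. Pair each edge of the arc $S-s_0$ with its endpoint further from $t_1$ in that arc. This is a bijection $ES-\{s_0\}\to VS-\{t_1\}$ that does not increase $\kappa$. The right hand side of \eqref{count} is therefore at least $\kappa(s_0)-\kappa(t_1)=\delta-1$.
\end{proof}

\begin{corollary}
\label{rank_bound}
If $Y$ is a full, edge-separated $r$-complex with at least $k$ cells of degree $n$, then $\rk\Gamma\geqslant d+k$.
\end{corollary}

\begin{proof}
Keep $k$ cells of degree $n$, discard the others and collapse until no free edges remain. If $k'$ cells are left, then the remaining graph has rank $\rk\Gamma-(k-k')$. If $k'=0$, this rank is at least $d$. If $k'\geqslant1$, it is at least $d+nk'-1\geqslant d+k'$ by Theorem \ref{inequality}.
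\end{proof}

\section{A criterion for primitivity}

The aim of this section is to handle a configuration in which Theorem \ref{inequality} gives no information: a graph of rank $d+1$ carrying two copies of $r$. The results apply equally to cyclic permutations of $r$, since these satisfy the same hypotheses and define the same group $Q$.

\begin{theorem}
\label{criterion}
Let $\Delta$ be a full labelled graph of rank $d+1$ and let $A$ and $B$ be closed paths at the same vertex, both spelling $r$. Then $AB^{-1}$ is primitive in $\pi_1(\Delta)$ if and only if it is unimodular. In particular, if $AB$ is primitive, then so is $AB^{-1}$.
\end{theorem}

\begin{proof}
We have $\overline{A}=\overline{B}=1$ and we are working in characteristic two. So every derivation satisfies $D(AB)=D(A)+D(B)=D(AB^{-1})$. Since primitive elements are unimodular, it suffices to assume that $AB^{-1}$ is unimodular and to prove that it is primitive. Note that $AB^{-1}$ is then non-trivial in $\pi_1(\Delta)$.

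The first edges at which $A$ and $B$ differ can be folded together. Repeat this until the two paths coincide. The element $AB^{-1}$ dies in the process, so some fold lowers the rank. All the graphs involved are full, so exactly one fold does. Let this fold be $\Delta'\to\Delta''$. It identifies two edges $e_1$ and $e_2$ with the same label, the same initial vertex and the same terminal vertex.

We keep the names $A$ and $B$ for the images of the two paths. The folds after $\Delta''$ are homotopy equivalences, so $A$ and $B$ are homotopic in $\Delta''$. They are reduced paths, since they spell a reduced word, and so they are equal in $\Delta''$. Now view them as maps $S\to\Delta'$ and put
\[
J=\{s\in ES\mid A(s)\neq B(s)\}.
\]
We have shown that $\{A(s),B(s)\}=\{e_1,e_2\}$ for all $s\in J$. Since $[A]=\sum_{s\in ES}g(\iota s)A(s)$, and similarly for $B$, the following holds in $C_1(\Delta')$:
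\[
[AB^{-1}]=[A]+[B]=\mu\cdot(e_1+e_2),\qquad\text{where }\mu=\sum_{s\in J}g(\iota s).
\]
The edges in $J$ have the same label, so their initial vertices are distinct. As $g$ is injective, $|\supp(\mu)|=|J|$.

The map $\Delta\to\Delta'$ is a homotopy equivalence, so $AB^{-1}$ is unimodular in $\pi_1(\Delta')$. Lemma \ref{unimodular} provides $\psi$ with $\mu\cdot\psi(e_1+e_2)=1$. By Lemma \ref{engulfing}, we have $|J|=1$. Hence $A$ and $B$ differ in a single edge, and $AB^{-1}$ is freely homotopic to $(e_1e_2^{-1})^{\pm1}$. By \eqref{once}, it is primitive in $\pi_1(\Delta')\cong\pi_1(\Delta)$.
\end{proof}

We now convert primitivity into a free edge. The decomposition used in the proof is a variant of the adjunction space of \cite{LW22}.

\begin{proposition}
\label{free_edge}
Let $\Delta$, $A$ and $B$ be as in Theorem \ref{criterion}. Suppose that $AB$ is primitive and that $A(s)\neq B(s)$ for all $s\in ES$. Then $AB$ crosses some edge of $\Delta$ exactly once.
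\end{proposition}

\begin{proof}
Let $W$ be obtained from $\Delta$ by attaching a disc along $AB^{-1}$. By Theorem \ref{criterion}, the group $\pi_1(W)$ is free of rank $d$.

Let $t_0$ be the base vertex of $S$. Let $\mathcal{E}$ be the graph with vertex set $E\Delta$ and with an edge joining $A(s)$ to $B(s)$ for each $s\in ES$. By hypothesis it has no loop edges. Let $\mathcal{V}$ be the graph with vertex set $V\Delta$ and with an edge joining $A(t)$ to $B(t)$ for each $t\in VS-\{t_0\}$. There is a map $\iota\colon\mathcal{E}\to\mathcal{V}$ that sends the edge $s$ to the edge $\iota s$ if $\iota s\neq t_0$, and to the vertex $A(t_0)=B(t_0)$ otherwise. Define $\tau\colon\mathcal{E}\to\mathcal{V}$ in the same way.

Foliate the disc by arcs joining corresponding points of $A$ and $B$. This identifies $W$ with the space obtained by gluing $\mathcal{E}\times[0,1]$ to $\mathcal{V}$ along $\iota$ and $\tau$. So $W$ is a graph of spaces whose vertex and edge spaces are the components of $\mathcal{V}$ and of $\mathcal{E}$. Its underlying graph $\widehat{\Delta}$ is the quotient of $\Delta$ in which $A$ and $B$ are identified edge by edge.

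Let $\mathcal{C}$ be a component of $\mathcal{E}$. Its edges correspond to edges of $S$ with a common label, and these have distinct initial vertices. So $\iota|_{\mathcal{C}}$ is the contraction of at most one edge, which is not a loop, followed by a map that is injective on edges. It is therefore $\pi_1$-injective. The same is true of $\tau|_{\mathcal{C}}$. Thus we have a graph of groups decomposition of $\pi_1(W)$, and each $\pi_1(\mathcal{C})$ embeds in the kernel of the epimorphism $\pi_1(W)\to\pi_1(\widehat{\Delta})$.

The graph $\widehat{\Delta}$ is full, so it has rank at least $d$ and this epimorphism is an isomorphism. Hence $\mathcal{E}$ is a forest. It has at least one edge, so it has a vertex of valence one. Such a vertex is an edge of $\Delta$ that is crossed exactly once by $AB$.
\end{proof}

\section{Lifting generators}
\label{sec:lifting}

In this section we prove Theorem \ref{main}. Call epimorphisms $\theta_1\colon H_1\to G$ and $\theta_2\colon H_2\to G$ \emph{equivalent} if $\theta_1=\theta_2\circ\alpha$ for some isomorphism $\alpha\colon H_1\to H_2$. Composing with an inner automorphism of $G$ does not change the equivalence class, so the choice of basepoints below is immaterial. We fix an epimorphism $\theta\colon F\to G$, and must show that it is equivalent to $\pi$.

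\subsection{Lifts and models}

A \emph{lift} is a subgroup $L\leqslant F$ such that $\pi|_L$ is an epimorphism equivalent to $\theta$. Suppose that $H$ is free of rank $d$ and that $f\colon H\to F$ is a homomorphism with $\pi\circ f$ equivalent to $\theta$. Then $f(H)$ maps onto $Q$ and so has rank at least $d$. Hence $f$ is injective and $f(H)$ is a lift. In particular, lifts exist.

A lift is \emph{good} if it contains a conjugate of $r$. The \emph{height} of a lift $L$ is the least $k$ such that $F$ is generated by $L$ together with $k$ conjugates of $r^n$. It is finite because $F=L\cdot\normal{r^n}$ and $F$ is finitely generated. Our goal is to find a lift of height zero.

\begin{definition}
A \emph{model} is an $r$-complex $Y$ whose cells are divided into \emph{ordinary} cells, all of degree $n$, and \emph{special} cells, of any degree, such that:
\begin{enumerate}
\item $\rk\Gamma=d+k$, where $k$ is the number of ordinary cells.
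\item If $Y^{\circ}$ is the union of $\Gamma$ and the ordinary cells, then $\pi_1(Y^{\circ})\to G$ is an epimorphism equivalent to $\theta$.
\end{enumerate}
\end{definition}

Every model is full. The special cells only serve to keep track of closed paths that spell powers of $r$.

\begin{lemma}
\label{collapse}
Let $Y$ be an edge-separated model. Collapse until no free edges remain, and let $Z$ be the result and $\Delta$ its graph. Then only ordinary cells are collapsed, and one of the following holds:
\begin{enumerate}
\item[(a)] $Z$ has no cells, and the image of $\pi_1(\Delta)$ in $F$ is a lift.
\item[(b)] $Z$ has exactly one cell, which is special, and the image of $\pi_1(\Delta)$ in $F$ is a good lift.
\item[(c)] $n=2$ and $Z$ has exactly one cell, which is ordinary. Its boundary is primitive in $\pi_1(\Delta)$, and the image of $\pi_1(\Delta)$ in $F$ is generated by a lift together with one conjugate of $r^2$.
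\end{enumerate}
In particular, $Y$ has at most one special cell, and if it has one, then a good lift exists.
\end{lemma}

\begin{proof}
Suppose that a special cell of a model crosses a free edge $e$. No ordinary cell crosses $e$, so by \eqref{once} the boundary of the special cell generates an infinite cyclic free factor of $\pi_1(Y^{\circ})$. This group is free of rank $d$, and the boundary is trivial in $Q$. So $Q$ is generated by $d-1$ elements, which is false. Thus only ordinary cells of a model can be collapsed. Such a collapse yields a model again, so $Z$ is an edge-separated model.

Suppose that $Z$ has $k'$ ordinary cells and that the degrees of its special cells sum to $j$. Theorem \ref{inequality} gives $d+k'\geqslant d+nk'+j-1$, that is,
\[
(n-1)k'+j\leqslant1.
\]
If $k'=0$, then $\pi_1(\Delta)\to G$ is equivalent to $\theta$, so the image of $\pi_1(\Delta)$ in $F$ is a lift. If also $j=0$, we have (a). If $j=1$, then a closed path in $\Delta$ spells $r$ and we have (b).

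Otherwise $k'=1$, $n=2$ and $j=0$. Then $\pi_1(\Delta)$ is free of rank $d+1$, and its quotient by the boundary $z$ of the cell is free of rank $d$. By Theorem \ref{classical}(2), we can write $\pi_1(\Delta)=H*\langle z\rangle$. The map $H\to\pi_1(Z)$ is an isomorphism, so the image of $H$ in $F$ is a lift. This gives (c).
\end{proof}

\subsection{Reducing the height}

\begin{proof}[Proof of Theorem \ref{main}]
After conjugating, we may assume that $r$ is cyclically reduced. Let $\theta\colon F\to G$ send $x_1,\ldots,x_d$ to the given generating tuple. If good lifts exist, let $L$ be a good lift of least height among the good lifts. If not, let $L$ be a lift of least height. Denote the height of $L$ by $k$. If $k=0$, then $L=F$, so $\theta=\pi\circ\alpha$ for some $\alpha\in\Aut(F)$, and $\alpha(x_1),\ldots,\alpha(x_d)$ is the required basis. We assume that $k\geqslant1$ and derive a contradiction.

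\medskip
\noindent\emph{The initial model.} Write
\[
F=\langle L,\,h_1r^nh_1^{-1},\ldots,h_kr^nh_k^{-1}\rangle.
\]
Replacing $h_i$ with $r$ whenever $h_i=1$, we may assume that each $h_i$ is a non-empty word. To the basepoint of $\Gamma_L$ attach $k$ arcs spelling $h_1,\ldots,h_k$. At the far end of each arc attach a cycle spelling $r^n$, and fill it with an ordinary cell. If $L$ is good, also attach a special cell of degree one along a closed path in $\Gamma_L$ that spells $r$. The result is a model $Y_0$, and it has a special cell if and only if a good lift exists.

The ordinary cells of $Y_0$ have embedded boundaries that are disjoint from each other and from $\Gamma_L$. The map $\sigma$ is injective on the boundary of the special cell. Hence $Y_0$ is vertex-separated.

\medskip
\noindent\emph{Folding.} The fundamental group of the graph of $Y_0$ maps onto $F$, so there is a sequence of folds $Y_0\to Y_1\to\cdots$ ending with a complex whose graph is the rose. This last complex has one vertex and a cell of degree $n\geqslant2$, so it is not vertex-separated. Let $Y$ be the first complex in the sequence that is not vertex-separated, and let $\Gamma$ be its graph.

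By Lemma \ref{one_fold}, the complex $Y$ is edge-separated. By Corollary \ref{rank_bound}, we have $\rk\Gamma\geqslant d+k$. So none of the folds leading to $Y$ has lowered the rank, and they are all homotopy equivalences. It follows that $Y$ is a model and that $\pi_1(\Gamma)\to F$ is surjective. By the choice of $Y$, there are distinct vertices $p,p'\in VP$ with
\[
\lambda(p)=\lambda(p'),\qquad\sigma(p)=\sigma(p').
\]

Apply Lemma \ref{collapse} to $Y$. Let $c_1,\ldots,c_m$ be the cells that are collapsed, in order, and let $e_1,\ldots,e_m$ be the corresponding free edges. Let $Z$ be the result and $\Delta$ its graph. Thus $\partial c_b$ crosses $e_b$ exactly once and avoids $e_1,\ldots,e_{b-1}$. We have $m=k$ in cases (a) and (b) of the lemma, and $m=k-1$ in case (c). There are three possibilities for $p$ and $p'$.

\medskip
\noindent\emph{Case 1: $p$ and $p'$ belong to different cells.} At most one cell survives in $Z$, so at least one of these two cells is collapsed. Let $c_a$ be the first of them to be collapsed, say the one containing $p$, and let $c'$ be the other. Then $\partial c'$ avoids $e_1,\ldots,e_a$.

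Starting from $p$, follow $P$ for $n|r|$ edges in the direction in which $S$ spells $r$, and let $\gamma$ be the image of this path in $\Gamma$. Define $\gamma'$ from $p'$ in the same way. So $\gamma$ runs once around $c_a$, while $\gamma'$ runs once around $c'$ if $c'$ is ordinary and $n$ times if it is special. These closed paths start at the same vertex and spell the same word. Hence $\omega=\gamma\gamma'^{-1}$ is a closed path whose image in $F$ is trivial. It crosses $e_a$ exactly once and avoids $e_1,\ldots,e_{a-1}$.

The rest of $\omega$ therefore provides a path $\eta$ from $\iota e_a$ to $\tau e_a$ that avoids $e_1,\ldots,e_a$ and has the same image in $F$ as $e_a$. Let $\rho\colon\Gamma\to\Gamma-e_a$ be the retraction that replaces $e_a$ with $\eta$. It does not change the image in $F$ of any path. In particular, $\pi_1(\Gamma-e_a)\to F$ is surjective.

For each $b\neq a$, the closed path $\rho(\partial c_b)$ crosses $e_b$ exactly once and avoids $e_1,\ldots,e_{b-1}$. Indeed, if $b>a$, then it equals $\partial c_b$, and if $b<a$, then $\eta$ avoids $e_1,\ldots,e_b$. Build $\Gamma-e_a$ from $\Delta$ by adding the edges $e_b$ with $b\neq a$ in decreasing order of $b$, and apply \eqref{once} at each step. This shows that $\pi_1(\Gamma-e_a)$ is generated by $\pi_1(\Delta)$ and $m-1$ further elements, each of which maps to a conjugate of $r^n$ in $F$.

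Hence $F$ is generated by the image of $\pi_1(\Delta)$ and $m-1$ conjugates of $r^n$. In each of the three cases of Lemma \ref{collapse}, we obtain a lift of height at most $k-1$. If good lifts exist, then $Y$ has a special cell, so we are in case (b) and the new lift is good. This contradicts the choice of $L$.

\medskip
In the remaining cases $p$ and $p'$ belong to the same cell $c$. This cell is ordinary, since the special cell has degree one. Cutting at $p$ and $p'$, we write $\partial c=AB$, where $A$ and $B$ are closed paths at $\lambda(p)$. They spell $r_*^{\,j}$ and $r_*^{\,n-j}$ for some cyclic permutation $r_*$ of $r$ and some $0<j<n$.

\medskip
\noindent\emph{Case 2: the cell $c$ is collapsed.} Say $c=c_a$. Exchanging $A$ and $B$ if necessary, we may assume that the unique crossing of $e_a$ occurs in $B$. Then $A$ is a closed path in the model obtained from $Y$ by collapsing $c_1,\ldots,c_a$. Attach a new special cell of degree $j$ along $A$, and call the resulting model $Y'$.

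The boundary edges of the cells of $Y'$ correspond to distinct edges of $P$, with the same images under $\lambda$ and $\sigma$. So $Y'$ is edge-separated. It has one more special cell than $Y$. By Lemma \ref{collapse} applied to $Y'$, the model $Y$ has no special cell and a good lift exists. But $Y_0$, and hence $Y$, has a special cell whenever a good lift exists. This is a contradiction.

\medskip
\noindent\emph{Case 3: the cell $c$ survives in $Z$.} We are in case (c) of Lemma \ref{collapse}. So $n=2$, the graph $\Delta$ is full of rank $d+1$, both $A$ and $B$ spell $r_*$, and $AB$ is primitive in $\pi_1(\Delta)$. Since $Z$ is edge-separated, $A(s)\neq B(s)$ for all $s\in ES$. By Proposition \ref{free_edge}, the complex $Z$ has a free edge. This final contradiction completes the proof.
\end{proof}

\section{Applications to isomorphisms}

We now drop the standing assumptions on $r$. Both remaining results from the introduction follow from the next statement. Corollary \ref{tame} is the case $w=r$.

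\begin{theorem}
\label{lifting_isomorphisms}
Let $F$ be free of finite rank, let $n\geqslant2$ and let $r,w\in F$, where $r\neq1$ is neither primitive nor a proper power. Every isomorphism $\phi\colon F/\normal{w^n}\to F/\normal{r^n}$ is induced by an automorphism of $F$ that sends $w$ to a conjugate of $r^{\pm1}$.
\end{theorem}

\begin{proof}
Let $\pi_w$ and $\pi_r$ be the two quotient maps. By Theorem \ref{main}, there is some $\alpha\in\Aut(F)$ with $\phi\circ\pi_w=\pi_r\circ\alpha$. Comparing kernels gives $\normal{\alpha(w)^n}=\normal{r^n}$. By Theorem \ref{classical}(1), the element $\alpha(w)^n$ is conjugate to $r^{\pm n}$. Roots in $F$ are unique, so $\alpha(w)$ is conjugate to $r^{\pm1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{magnus}]
Clearly (2) implies (1), so assume (1). Both groups have torsion, so $u$ and $v$ are non-trivial. Write $u=r^n$ and $v=w^m$ with $n,m\geqslant1$, where $r$ and $w$ are not proper powers. By Theorem \ref{classical}(3), both $n$ and $m$ equal the largest order of a torsion element, so $n=m\geqslant2$. The two groups admit $n^{\rk F}$ and $n^{\rk F'}$ homomorphisms to $\Z/n\Z$. So the ranks agree, and we may take $F'=F$, of rank $d$.

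If $r$ is not primitive, then (2) follows from Theorem \ref{lifting_isomorphisms} after composing with an inner automorphism. Suppose that $r$ is primitive. Killing all torsion elements gives $F/\normal{w}\cong F/\normal{r}$, which is generated by $d-1$ elements. So $w$ is primitive by Theorem \ref{classical}(2), and some automorphism of $F$ sends $w$ to $r$.

Finally, condition (2) is decided by Whitehead's algorithm, see \cite[Section I.4]{LS77}.
\end{proof}

Theorem \ref{main} also identifies the standard Nielsen class of a torsion-free one-relator group.

\begin{corollary}
Let $F$ be free of finite rank $d$ and let $1\neq r\in F$ be neither primitive nor a proper power. A generating $d$-tuple of $F/\normal{r}$ lifts to a basis of $F$ if and only if it lifts to a generating tuple of $F/\normal{r^2}$.
\end{corollary}

\subsection{Two examples and a question}
\label{sec:examples}

The following well-known examples show that the hypotheses of Theorem \ref{main} are needed.

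\begin{example}
Let $r=x_1$, so that $G\cong\Z/n\Z*F_{d-1}$. If $j$ is coprime to $n$, then $(x_1^j,x_2,\ldots,x_d)$ generates $G$. Its image in $(\Z/n\Z)^d$ has determinant $j$, so it lifts to a basis of $F$ only if $j\equiv\pm1\pmod n$.
\end{example}

\begin{example}
This example is of the kind found in \cite{Zi70,MP71}. Let
\[
r=a^2b^{-5},\qquad w=a^2b^{-2}a^2b^{-3}
\]
in $F=F(a,b)$. Introducing the generator $c=a^2b^{-2}$ turns the relation $w=1$ into $b=c^2$, so
\[
F/\normal{w}\cong\langle a,c\mid a^2=c^5\rangle\cong F/\normal{r}.
\]
The Whitehead automorphisms $a\mapsto ab^{\pm1}$ and $b\mapsto ba^{\pm1}$ send $w$ to cyclic words of lengths $9$, $13$, $10$ and $14$. So $w$, which has length $9$, is of minimal length in its orbit, and this orbit does not contain $r^{\pm1}$. Thus Theorem \ref{lifting_isomorphisms}, and hence Theorem \ref{main}, fails for $n=1$. By Theorem \ref{magnus}, the groups $F/\normal{w^n}$ and $F/\normal{r^n}$ are non-isomorphic for every $n\geqslant2$.
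\end{example}

Our proof uses the minimality of the tuple each time it applies Theorem \ref{inequality}, and it does not classify larger tuples.

\begin{question}
Let $G$ be as in Theorem \ref{main} and let $m>d$. Which generating $m$-tuples of $G$ lift to generating tuples of $F$?
\end{question}

\end{document}
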